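\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\mi}{\widetilde M}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\begin{document}

\title[Finiteness on graph manifolds]{Free Seifert pieces and finiteness of pseudo-Anosov flows on graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barbot and Fenley proved that, in a free Seifert piece, a pseudo-Anosov flow is a hyperbolic blow up of a finite cover of a geodesic flow. We sharpen this theorem when the ambient manifold is a closed orientable graph manifold. The topology of the manifold bounds both the degree of the cover and the size of the blow up. The local models, together with discrete gluing data, determine the whole flow. It follows that such a manifold carries only finitely many pseudo-Anosov flows up to orbital equivalence. We do not assume transitivity, and the conclusion holds in the manifold itself rather than in a finite cover.
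\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article passes from the structure of pseudo-Anosov flows in Seifert pieces to their finiteness on graph manifolds. By a \emph{graph manifold} we mean a closed, orientable, irreducible $3$-manifold whose JSJ pieces are all Seifert fibered, and which is neither Seifert fibered nor covered by a torus bundle. Anosov flows count as pseudo-Anosov flows. Two flows are \emph{orbitally equivalent} if some homeomorphism carries the orbits of one to the orbits of the other.

A Seifert piece is \emph{periodic} for a flow if a power of its fiber is freely homotopic to a closed orbit, and \emph{free} otherwise. The main theorem of Barbot and Fenley \cite{BF21} describes the flow in a non-elementary free piece. One takes the geodesic flow of a compact hyperbolic orbifold with geodesic boundary, passes to a cover of some degree $k$ along the fibers, and performs a \emph{hyperbolic blow up}, which inserts finitely many closed orbits in the boundary tori. The theorem bounds neither $k$ nor the number of inserted orbits, and it does not say whether the pieces determine the flow. Its authors proposed finiteness on graph manifolds as the next step. We prove the following.

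\medskip\noindent
{\bf Main theorem.} {\it Let $M$ be a graph manifold.
\begin{enumerate}
\item There is an integer $N=N(M)$ with the following property. For every pseudo-Anosov flow on $M$ and every free piece, the model of \cite{BF21} has degree $k\le N$, and each of its boundary tori consists of at most $N$ elementary Birkhoff annuli. There is no blow up along a boundary torus that faces a free piece.
\item A pseudo-Anosov flow on $M$ is determined up to orbital equivalence by its skeleton, that is, by its local models and the matching of their lozenges along the JSJ tori.
\item The manifold $M$ carries only finitely many pseudo-Anosov flows up to orbital equivalence.
\end{enumerate}}
\medskip

The skeleton is defined in Definition \ref{def:skeleton}. The flows may be non-transitive, they may have singular orbits, and their Birkhoff tori need not be embedded in $M$. The pieces may have exceptional fibers and non-orientable bases.

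\head{Sketch of the proof}

We work in the orbit space. The lozenges associated with the JSJ tori act as doors between certain regions, which we call rooms. A room is either a free piece or a scalloped region between two periodic pieces. Each room provides an explicit chart of the orbit space. We show that these charts cover everything but a discrete set, and that a dense set of leaves is located by finite sequences of doors. This recovers the orbit space from the skeleton and proves (2).

For (1), the Euler numbers of the free pieces give a linear system for the degrees. Its matrix is symmetric, but may be singular. The key point is that the right hand side has constant sign on each connected union of free pieces. This forces the non-negative solutions to form a compact set. An Euler characteristic count then bounds the number of doors. With these bounds, there are finitely many skeletons up to automorphisms of $\pi_1(M)$, which proves (3).

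\head{What was previously known}

For Seifert manifolds and solvable manifolds, which we have excluded, the flows were classified in \cite{Gh,Pl,Ba96,BF13}. Barbot and Fenley described periodic pieces in \cite{BF13}, and classified the flows all of whose pieces are periodic in \cite{BF15}. B\'eguin and Yu \cite{BY} proved a uniqueness theorem for transitive flows obtained by gluing along transverse tori.

The closest earlier work is that of Barthelm\'e and Paulet \cite{BP}. They prove a uniqueness theorem for gluings of \emph{transitive} flows. They deduce that the transitive pseudo-Anosov flows on a graph manifold fall into finitely many classes \emph{after lifting to a finite cover}. They obtain finiteness in $M$ itself for transitive flows whose JSJ tori can be made quasi-transverse and embedded, when the pieces have orientable surfaces as bases. They also ask whether the cover can be removed in general. Their proof goes through the classification of transitive flows by free homotopy data \cite{BFrM}. For graph manifolds, the Main theorem removes both the cover and the transitivity hypothesis. Their results also allow certain atoroidal pieces, which we do not treat. For closed hyperbolic manifolds, finiteness was recently proved by Gabai and Li \cite{GL}; see also Bowden and Colin \cite{BC}.

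The plan of combining finitely many local models with uniqueness of gluing is that of \cite{BF21,BP}. The coding of orbits by the lozenges they cross is borrowed from \cite{BF15}. Symmetric matrices like ours are classical in the topology of graph manifolds \cite{BS}, and the role of twists along the fibers in counting covers of geodesic flows appears in \cite{BFcov}. What we add is the reconstruction of the orbit space in the presence of free pieces and without transitivity, the sign argument that bounds the degrees, and a count of skeletons carried out in $\pi_1(M)$ itself.

\head{The future}

We do not decide which skeletons are realized by flows. Unlike the theorem of \cite{BF21}, our results also require all the pieces of $M$ to be Seifert fibered. Bounding the degree of a free piece that adjoins an atoroidal piece is a natural next problem.

\section{Background}\label{sec:background}

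\head{Graph manifolds}

Let $M$ be a graph manifold and $G=\pi_1(M)$. Cut $M$ along the tori and one-sided Klein bottles of its geometric decomposition. Each piece fibers over a hyperbolic orbifold with non-empty boundary, whose only singularities are cone points. The group $G$ acts on the dual tree $T$. The Klein bottles correspond to the edges that are inverted by some element.

For a vertex $v$, let $G_v$ be its stabilizer, let $h_v$ be a generator of the fiber subgroup, and put $\Gamma_v=G_v/\langle h_v\rangle$. The edges at $v$ correspond to the gaps of the limit set in any convex cocompact uniformization of the base. For an edge $e$, let $G_e\cong\Z^2$ be the subgroup fixing both endpoints. The fibers of the two endpoints are independent in $G_e$, and an element fixing two edges at $v$ is a power of $h_v$. Hence
\begin{equation}\label{eq:ray}
\text{no non-trivial element of $G$ fixes a ray of $T$ pointwise.}
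\end{equation}

\head{Orbit space and lozenges}

Let $\Phi$ be a topological pseudo-Anosov flow on $M$, as in \cite{BM}. One prongs are not allowed. The space $\oo$ of orbits of the lifted flow in $\mi$ is a plane \cite{FM}, with $G$-invariant stable and unstable foliations. We identify a point of $\oo$ with the corresponding orbit. Orbits in one stable leaf are forward asymptotic, and orbits in one unstable leaf are backward asymptotic. A \emph{quadrant} at $p\in\oo$ is a component of the complement of the two leaves through $p$. There are at least four quadrants at each point.

A lozenge $L$ is an open set with a product structure $I^s(L)\times I^u(L)$. Here $I^s(L)$ and $I^u(L)$ are the intervals of stable and unstable leaves that cross $L$. It has two corners. A stable side and an unstable side issue from each corner, and each corner corresponds to one end of $I^s(L)$ and one end of $I^u(L)$. Two lozenges are \emph{adjacent} if they share a side.

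We use the following known facts. A leaf or a point is \emph{periodic} if its stabilizer is non-trivial.

\begin{fact}[{\cite[Section 2]{BBM}, \cite{BM}}]\label{f:periodic}
The stabilizer of a periodic leaf is cyclic. Its non-trivial elements all fix one and the same point of the leaf, and no other. The $G$-orbit of a periodic point is closed and discrete. The periodic stable leaves are dense in $\oo$, and so are the periodic unstable leaves.
\end{fact}

\begin{fact}[\cite{Fe98,Fe99}]\label{f:tree}
Suppose that $g\neq1$ has a non-trivial power that fixes a point. Let $\cT(g)$ be the graph whose vertices are the points fixed by some non-trivial power of $g$, and whose edges are the lozenges joining them. Then $\cT(g)$ is a locally finite tree. Its lozenges are pairwise disjoint and miss the leaves through its vertices.
\end{fact}

Suppose that such a $g$ lies in a subgroup $H\cong\Z^2$. Since stabilizers are cyclic, $H$ preserves a unique line of $\cT(g)$, on which it acts cocompactly by translations. We call this chain of lozenges an \emph{axis} of $H$.

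\begin{fact}[{\cite{Fe98,BF13}, \cite[Chapter 4]{BM}}]\label{f:Z2}
If $H\cong\Z^2$ has an axis, then one of the following holds.
\begin{enumerate}
\item[(a)] The elements of $H$ with a fixed point lie in one cyclic subgroup, and the axis is unique.
\item[(b)] They lie in two cyclic subgroups, and there are two axes. These fill a \emph{scalloped region}: an open subset of $\oo$, foliated as $\R\times\R$, in which the lozenges of one axis are the strips $]j,j+1[\,\times\R$, adjacent along stable sides, and those of the other are the strips $\R\times\,]j,j+1[$, adjacent along unstable sides.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{Ba95b,BF13}]\label{f:plane}
Let $\cC$ be an axis of $H$. There is a properly embedded, $H$-invariant, $H$-cocompact plane $\Pi\subset\mi$ containing the corners of $\cC$. Each orbit in a lozenge of $\cC$ crosses $\Pi$ transversely and exactly once. All other orbits, except the corners, miss $\Pi$.
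\end{fact}

\begin{theorem}[Barbot \cite{Ba95a}; see \cite{BM} for pseudo-Anosov flows]\label{t:barbot}
Two pseudo-Anosov flows are orbitally equivalent if there is a foliation preserving homeomorphism of their orbit spaces that is equivariant for an isomorphism of the fundamental groups.
\end{theorem}

\head{Free pieces}

View $\widetilde{\mathrm{PGL}}(2,\R)$ as acting on $\R=\widetilde{\R\mathbb P}{}^1$, and let $\tau$ be the positive generator of the deck group. The next statement is the main theorem of \cite{BF21}, written in the coordinates of Sections 4--7 of that paper.

\begin{theorem}[Barbot--Fenley]\label{t:free}
Let $v$ be a vertex whose piece is free. There are an integer $k_v\geq1$ and a homomorphism $\rho:G_v\to\widetilde{\mathrm{PGL}}(2,\R)$, with $\rho(h_v)=\tau^{k_v}$, that lifts a convex cocompact uniformization of the base and has the following properties. Let $\mu\subset\R$ be the preimage of the limit set. For $x\in\R$, let $x^-\le x\le x^+$ be the nearest points of $\mu$ on either side, so that $x^\pm=x$ on $\mu$.
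\begin{enumerate}
\item[(a)] There are $G_v$-invariant lines $A^s\cong\R$ and $A^u\cong\R$ in the two leaf spaces, each with minimal set $\mu$. An element $g$ acts on $\mu\subset A^s$ by $\rho(g)$. It acts on $\mu\subset A^u$ by $\rho(g)$ or $\tau\rho(g)$, according as $\rho(g)$ is increasing or decreasing.
\item[(b)] Taking the intersection of two leaves defines a continuous injection into $\oo$ of the set
\[
D=\{(x,y)\in A^s\times A^u:\ x^+<y^-,\ \ y^+<\tau x^-\}.
\]
The orbits in $D\cap(\mu\times\mu)$ form a compact subset of $\mi/G_v$.
\item[(c)] Let $]a,b[$ be a gap of $\mu$, belonging to the edge $e$ at $v$. Finitely many stable leaves cut the rectangle $]a,b[\,\times\,]b,\tau a[$ into lozenges adjacent along stable sides. Finitely many unstable leaves cut the rectangle $]b,\tau a[\,\times\,]\tau a,\tau b[$ into lozenges adjacent along unstable sides. The lozenges obtained from all the gaps $\tau^j]a,b[$ form an axis of $G_e$. Consecutive rectangles meet at the corners $(\tau^ja,\tau^jb)$ and $(\tau^jb,\tau^{j+1}a)$.
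\end{enumerate}
\end{theorem}

We call the corners listed in (c) \emph{true corners}. At a true corner the two lozenges are not adjacent, since a single quadrant lies between them on one side. The cutting leaves in (c) constitute the hyperbolic blow up. The lozenges of the axis, modulo $G_e$, correspond to the elementary Birkhoff annuli of the boundary torus.

\section{Rooms and walls associated to a pseudo-Anosov flow}\label{sec:rooms}

Fix $\Phi$. Every statement in this section and the next has a time reversed version, which we use without comment.

\subsection{The subdivided tree}

Each vertex of $T$ is free or periodic. Subdivide every edge whose two ends have the same type, and call the resulting tree $T'$. Its vertices are of two kinds.
\begin{itemize}
\item The \emph{rooms} are the free vertices and the midpoints of edges with two periodic ends. The latter are called \emph{scalloped rooms}.
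\item The \emph{walls} are the periodic vertices and the midpoints of edges with two free ends. The latter are called \emph{thin walls}.
\end{itemize}
Each edge of $T'$ joins a room to a wall. So $G$ acts on $T'$ without inversions, and each edge stabilizer $G_e$ is isomorphic to $\Z^2$.

Replace the surface in $M$ corresponding to each subdivided edge by the boundary of a regular neighborhood. Then $T'$ is dual to a system of tori. Each edge $e$ gives a plane $X_e\subset\mi$ bounding two \emph{half-spaces}, and each vertex $z$ gives a $G_z$-cocompact region $\mi_z$. We say that a ray of an orbit \emph{stays near} a set if it remains at bounded distance from that set.

To each edge $e$ of $T'$ we attach an axis $\cC_e$ of $G_e$. If $e$ has a free endpoint, we take the chain of Theorem \ref{t:free}(c). If $e$ has a periodic endpoint $w$, we take the axis in $\cT(h_w)$. A chain with true corners cannot occur in case (b) of Fact \ref{f:Z2}. Hence the two rules agree when both apply, and the two edges at a thin wall have the same chain. At a scalloped room the two fibers are independent, so we are in case (b), and the two edges carry the two axes.

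For a thin wall $w$, let $\cT_w$ be the common chain of its two edges. For a periodic vertex $w$, let $\cT_w$ be the minimal $G_w$-invariant subtree of $\cT(h_w)$. In both cases $\cT_w$ contains $\cC_e$ for every edge $e$ at $w$.

\begin{lemma}\label{l:wall}
If $w$ is periodic, then $h_w$ acts trivially on $\cT_w$, and $\Gamma_w$ acts properly and cocompactly. For every wall $w$, each lozenge of $\cT_w$ lies in $\cC_e$ for at least two edges $e$ at $w$.
\end{lemma}

\begin{proof}
The statement is clear for a thin wall, so let $w$ be periodic. A power of $h_w$ fixes a vertex of $\cT(h_w)$, so $h_w$ has a fixed point in this tree. Its fixed set is a $G_w$-invariant subtree, and therefore contains $\cT_w$. Vertex stabilizers in $G_w$ are cyclic and contain $h_w$, so they have finite image in $\Gamma_w$. The action is cocompact because it is minimal and $\Gamma_w$ is finitely generated.

The space of ends of $\cT_w$ is thus equivariantly identified with the limit set of a uniformization of the base. The two ends of $\cC_e$ are the endpoints of the gap belonging to $e$. An edge of $\cT_w$ splits the limit set into two disjoint, non-empty, closed subsets of the circle. At least two gaps have an endpoint in each of them.
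\end{proof}

A \emph{door} is a pair $(w,L)$, where $L$ is a lozenge of $\cT_w$. We usually write just $L$. There are finitely many doors modulo $G$, so the set $\Theta\subset\oo$ of their corners is closed and discrete.

\subsection{The chart of a room}

We attach to each room $r$ two lines of leaves $A^s_r$ and $A^u_r$, closed nowhere dense subsets $K^s_r\subset A^s_r$ and $K^u_r\subset A^u_r$, and a set $D_r\subset A^s_r\times A^u_r$. We also divide the lozenges of the chains $\cC_e$, for $e$ at $r$, into \emph{exits} and \emph{entrances}.

If $r$ is free, the lines are those of Theorem \ref{t:free}. The sets $K^s_r$ and $K^u_r$ consist of $\mu$ and the cutting leaves, and $D_r$ is $D$ minus the true corners. The exits are the lozenges in the rectangles $]a,b[\,\times\,]b,\tau a[$, and the other lozenges are the entrances.

If $r$ is scalloped, then $D_r=\R\times\R$ is the scalloped region and $K^s_r=K^u_r=\Z$. The exits are the strips $]j,j+1[\,\times\R$ and the entrances are the strips $\R\times\,]j,j+1[$.

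A \emph{cell} of $A^s_r$ is a point of $K^s_r$ or a component of its complement. Cells of $A^u_r$ are defined in the same way.

\begin{lemma}\label{l:room}
Every room $r$ has the following properties.
\begin{enumerate}
\item[(R1)] The set $D_r$ is a union of products of cells, and it embeds as an open subset of $\oo$.
\item[(R2)] The components of $A^s_r-K^s_r$ are the intervals $I^s(L)$, where $L$ is an exit. An exit $L$ consists of all the points of $D_r$ whose stable leaf is in $I^s(L)$. Its stable sides lie in $D_r$, and $I^u(L)$ is a union of cells. The symmetric statements hold for entrances.
\item[(R3)] Two consecutive lozenges of $\cC_e$ are either two exits adjacent along a stable side, or two entrances adjacent along an unstable side, or an exit and an entrance meeting at a true corner. In the last case, $D_r$ contains the germ at this corner of the quadrant between the stable side of the exit and the unstable side of the entrance.
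\item[(R4)] There is a $G_r$-invariant set of orbits $Z_r\subset D_r\cup\Theta$, compact in $\mi/G_r$, that meets every leaf of $K^s_r$ and of $K^u_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a scalloped room this is immediate, with $Z_r$ the set of corners of the two chains.

Let $r$ be free. The functions $x\mapsto x^\pm$ jump only at endpoints of gaps. Since $\mu$ is perfect, no two gaps share an endpoint. It follows that the inequality $x^+<y^-$ persists near a point of $D$ unless that point is $(a,b)$ for a gap $]a,b[$. Likewise $y^+<\tau x^-$ persists unless the point is $(b,\tau a)$. So $D_r$ is open in $\R^2$, and (R1) follows from invariance of domain.

If $x$ lies in a gap $]a,b[$, the inequalities defining $D$ reduce to $b<y<\tau a$. They also hold for these $y$ when $x=a$ or $x=b$. This gives (R2). The quadrant in (R3) is $\{x<a,\ y>b\}$ at the corner $(a,b)$, and $\{x>b,\ y<\tau a\}$ at the corner $(b,\tau a)$. For (R4), take $D\cap(\mu\times\mu)$ together with the corners of the chains at $r$.
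\end{proof}

\subsection{The direction of a door}

\begin{lemma}\label{l:generic}
Let $H_1,\dots,H_n$ be subgroups of $G$, each cyclic or an edge group. Every interval $J$ of stable leaves crossing an unstable segment contains a periodic leaf whose stabilizer meets every $H_i$ trivially.
\end{lemma}

\begin{proof}
By Facts \ref{f:periodic} and \ref{f:Z2}, the elements of the $H_i$ that preserve a leaf lie in finitely many cyclic groups $\langle g_1\rangle,\dots,\langle g_m\rangle$. Suppose that a leaf $s\in J$ is preserved by a non-trivial power of $g_1$, and let $p$ be its periodic point. The leaves of $J$ close to $s$ cross the unstable leaf of $p$. None of them, except $s$, is preserved by a non-trivial power of $g_1$, for this would produce a second fixed point in that unstable leaf.

So we can shrink $J$ until it contains no leaf preserved by a non-trivial power of $g_1$. Do the same for $g_2,\dots,g_m$, and then use the density of periodic leaves.
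\end{proof}

Call a leaf \emph{$e$-generic} if it is periodic and its stabilizer $\langle g\rangle$ meets $G_e$ trivially. Along the forward ray of an orbit in an $e$-generic stable leaf, the distance to $X_e$ tends to infinity. Otherwise infinitely many points $g^n\tilde p$ would lie at bounded distance from $X_e$, for a fixed $\tilde p\in\mi$. Since $X_e$ is $G_e$-cocompact, some non-trivial power of $g$ would then lie in $G_e$. In particular such a ray stays near exactly one of the two half-spaces of $e$.

Choose planes $\Pi_e$ for the chains $\cC_e$ as in Fact \ref{f:plane}, equivariantly in $e$. The planes $\Pi_e$ and $X_e$ project to homologous tori in $\mi/G_e$, so the two partitions of $\mi/G_e$ that they define agree outside a compact set. Thus each component of $\mi-\Pi_e$ coincides with a half-space of $e$ outside the $R$-neighborhood of $X_e$, where $R$ is independent of $e$.

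All the orbits in a lozenge $L$ of $\cC_e$ cross $\Pi_e$ in the same direction. We say that $L$ \emph{points} along $e$ toward the endpoint on whose side they arrive.

\begin{proposition}\label{p:doors}
Every door is an exit for exactly one edge at its wall, and an entrance for exactly one other edge at its wall. It lies in no other chain at that wall. Along an edge at a room $r$, exits point away from $r$ and entrances point toward $r$.
\end{proposition}

\begin{proof}
Suppose that $L$ lies in $\cC_e$ and $\cC_f$, where $e\neq f$ are edges at a wall $w$, and that it points away from $w$ along both. Take an orbit of $L$ in an $e$-generic stable leaf. Its forward ray stays near the half-space beyond $e$ and near the half-space beyond $f$. These lie on opposite sides of $X_e$, which is a contradiction. In the same way $L$ cannot point toward $w$ along both edges. By Lemma \ref{l:wall}, $L$ therefore lies in exactly two chains at $w$, and it points toward $w$ along one edge and away from $w$ along the other. It remains to prove the last assertion, and it is enough to treat exits.

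\smallskip\noindent
{\bf Case 1: $r$ is free.} Let $L\in\cC_e$ be an exit. The interval $I^u(L)=\,]b,\tau a[$ meets $\mu$. So it contains a leaf preserved by an element of $G_r$ whose image in $\Gamma_r$ is hyperbolic and not peripheral. This leaf is $e$-generic, and the backward rays of its orbits stay near $\mi_r$. Hence $L$ points away from $r$.

\smallskip\noindent
{\bf Case 2: $r$ is scalloped.} Let $e$ join $r$ to the periodic vertex $w$, with $\cC_e$ the chain of exits. An $e$-generic unstable leaf crossing the scalloped region meets every lozenge of $\cC_e$. So all these lozenges point the same way.

The tree $\cT_w$ is not a line. Hence it has a lozenge $L_0\notin\cC_e$ with a corner $\theta$ on $\cC_e$. Let $L_1$ and $L_2$ be the lozenges of $\cC_e$ at $\theta$. Let $Y$ be the union of the quadrants at $\theta$ that contain neither $L_1$ nor $L_2$, together with the half-leaves bounding these quadrants. Since $L_1$ and $L_2$ share their stable side at $\theta$, the set $Y$ is connected and contains the unstable side of $L_1$ at $\theta$. It also contains $L_0$. By Fact \ref{f:tree}, each half of $\cC_e$ remains in the quadrant of $L_1$ or in that of $L_2$. So the orbits of $Y$ miss $\Pi_e$, and they all lie on one side of it.

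The lozenge $L_0$ belongs to $\cC_f$ for some edge $f\ne e$ at $w$. Take an orbit of $L_0$ both of whose leaves are $e$-generic. One of its rays stays near the half-space beyond $f$. Therefore $Y$ lies on the side of $\Pi_e$ corresponding to $w$.

Finally take an $e$-generic stable leaf crossing $L_1$. It meets the unstable side of $L_1$, and hence meets $Y$. Its orbits thus end on the side of $w$, so $L_1$ points toward $w$.
\end{proof}

So each door leads from one room to another.

\section{Reconstructing the orbit space}\label{sec:reconstruct}

\begin{define}\label{def:skeleton}
The \emph{local model} $\cM_w$ of a wall $w$ is the abstract tree $\cT_w$, with its lines $\cC_e$ labelled by the edges at $w$. The local model $\cM_r$ of a room $r$ consists of:
\begin{itemize}
\item the sets of cells of $A^s_r$ and of $A^u_r$, with their linear orders up to reversal;
\item the set of products of cells contained in $D_r$;
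\item the abstract lines $\cC_e$, for $e$ at $r$, together with the following data for each lozenge $L$ of $\cC_e$: whether it is an exit or an entrance, the intervals $I^s(L)$ and $I^u(L)$, and the ends of these intervals that correspond to each corner of $L$.
\end{itemize}
The \emph{skeleton} of $\Phi$ consists of $T'$, the local models, the identification of the two copies of each line $\cC_e$, and the action of $G$ on all of these. An \emph{isomorphism} of skeletons is an isomorphism of these data that is equivariant for an isomorphism of the groups.
\end{define}

\begin{theorem}\label{t:rigid}
Two pseudo-Anosov flows on graph manifolds with isomorphic skeletons are orbitally equivalent.
\end{theorem}

\subsection{Itineraries}

Let $p\in D_r$. If the stable leaf of $p$ lies in $K^s_r$, we stop. Otherwise $p$ lies in a unique exit $L$ of $r$, by (R2). This door is an entrance of a room $r_1$, so $p\in D_{r_1}$, and we repeat. Proceeding in the same way backward, we obtain a path in $T'$ through $r$. We call it the \emph{itinerary} $\iota$ of $(p,r)$. Its forward part depends only on the stable leaf of $p$.

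The path $\iota$ does not backtrack at a wall, by Proposition \ref{p:doors}. It does not backtrack at a room either, because the lozenges of one chain are disjoint. So it is a geodesic. Each of its extremities $\iota^-$ and $\iota^+$ is a room or an end of $T'$.

\begin{lemma}\label{l:shadow}
For every edge $e$, the forward ray of $p$ stays near the half-space of $e$ on the side of $\iota^+$. If $\iota^+$ is an end, this ray eventually remains inside that half-space, and it meets $\bigcup_f\Pi_f$ at arbitrarily large times.
\end{lemma}

\begin{proof}
If $\iota^+$ is a room $r'$, then $p$ is forward asymptotic to an orbit of $Z_{r'}$. So its forward ray stays near $\mi_{r'}$.

Otherwise let $e_1,e_2,\dots$ be the forward edges of $\iota$. By Proposition \ref{p:doors}, the orbit crosses each $\Pi_{e_n}$ in the direction of $\iota^+$. Afterwards it remains within $R$ of the half-space beyond $e_n$. The distance from these half-spaces to any given point, or to any given plane $X_e$, tends to infinity with $n$. Both assertions follow.
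\end{proof}

\begin{lemma}\label{l:dense}
The leaves with finite forward itinerary are dense in $A^s_r$.
\end{lemma}

\begin{proof}
Suppose that an open interval $J\subset A^s_r$ contains no such leaf. Then $J$ misses $K^s_r$, so it lies in $I^s(L)$ for a single exit $L$. By induction, all the leaves of $J$ have the same forward itinerary, which tends to an end $\xi$ of $T'$.

By Lemma \ref{l:shadow}, $\xi$ is determined by the forward ray of any orbit in a leaf of $J$. So the stabilizer of each leaf of $J$ fixes $\xi$. By \eqref{eq:ray}, the signed translation length embeds the stabilizer of $\xi$ in $\Z$. Hence all the periodic leaves of $J$ have their stabilizers in one cyclic group. This contradicts Lemma \ref{l:generic}.
\end{proof}

\subsection{The charts form an atlas}

Let $U=\bigcup_r D_r\subset\oo$.

\begin{lemma}\label{l:cover}
We have $\oo=U\cup\Theta$.
\end{lemma}

\begin{proof}
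We first show that $U\cup\Theta$ is open. Let $\theta$ be a corner of a door $L$. This door is an exit of some room. By (R2) and (R3), if we turn around $\theta$ from $L$ across its stable side, we reach another door with corner $\theta$ without leaving $U$. The same holds across the unstable side, because $L$ is also an entrance. We can therefore make a full turn, and $U$ contains a punctured neighborhood of $\theta$.

Let $W$ be the complement of $U\cup\Theta$. Its orbits project to a closed, flow invariant subset of $M$. Let $Z\subset M$ be the union of the projections of all the sets $Z_r$ and $\Pi_e$. It is compact and disjoint from the projection of $W$.

The $\omega$-limit set in $M$ of each orbit of $U\cup\Theta$ meets $Z$. This is clear for a corner. It follows from (R4) when the forward itinerary is finite, and from Lemma \ref{l:shadow} when it is infinite. On the other hand, the $\omega$-limit set of an orbit of $W$ misses $Z$. Orbits in one stable leaf have the same $\omega$-limit set, so $W$ is a union of stable leaves.

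By symmetry $W$ is also a union of unstable leaves. Hence it is open. Since $\oo$ is connected and $U\neq\emptyset$, the set $W$ is empty.
\end{proof}

\begin{lemma}\label{l:overlap}
Let $r$ and $r_1$ be rooms. For a dense set of points $p\in D_r\cap D_{r_1}$, the itinerary of $(p,r)$ passes through $r_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:generic}, it is enough to consider points $p$ both of whose leaves are $e$-generic for every edge $e$ of the segment $[r,r_1]$. Let $\iota$ and $\iota_1$ be the itineraries of $(p,r)$ and $(p,r_1)$, and fix such an edge $e$.

The forward ray of $p$ stays near only one half-space of $e$. By Lemma \ref{l:shadow}, $\iota^+$ and $\iota_1^+$ are on the same side of $e$. So are $\iota^-$ and $\iota_1^-$. If $\iota$ did not cross $e$, then both geodesics would lie entirely on one side of $e$. This is impossible, since one contains $r$ and the other contains $r_1$. So $\iota$ contains every edge of $[r,r_1]$.
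\end{proof}

\subsection{Proof of Theorem \ref{t:rigid}}

Fix an isomorphism of skeletons, and denote the corresponding objects for the second flow by primes. For a room $r$, let $E_n(r)\subset A^s_r$ be the set of leaves whose forward itinerary goes through at most $n$ doors. Writing $r(L)$ for the room to which an exit $L$ leads, we have
\[
E_0(r)=K^s_r,\qquad E_{n+1}(r)=K^s_r\ \cup\bigcup_{L\text{ exit of }r}\big(E_n(r(L))\cap I^s(L)\big).
\]

We define monotone bijections $E_n(r)\to E_n(r')$ by induction on $n$, for all rooms at once. They will respect the given correspondence of cells. On $K^s_r$ we use the isomorphism of local models. On $E_n(r(L))\cap I^s(L)$ we use the map already defined for $r(L)$, which sends this set onto $E_n(r(L)')\cap I^s(L')$.

The result is monotone for the following reason. The local isomorphisms at $r$ and at $r(L)$ match the ends of $I^s(L)$ with those of $I^s(L')$ in the same way, because both are dictated by the matching of the corners of $L$ and $L'$.

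These maps extend one another and are equivariant. By Lemma \ref{l:dense}, their union extends uniquely to a homeomorphism $F^s_r:A^s_r\to A^s_{r'}$. We construct $F^u_r$ in the same way, from backward itineraries. By uniqueness these homeomorphisms are equivariant. Moreover, if a door $L$ joins two rooms, then the maps of the two rooms agree on $I^s(L)$ and on $I^u(L)$.

By (R1), the product $F_r=F^s_r\times F^u_r$ is a homeomorphism from $D_r$ onto $D_{r'}$. The maps of two rooms joined by a door agree on that door. By Lemma \ref{l:overlap}, $F_r$ and $F_{r_1}$ agree on a dense subset of $D_r\cap D_{r_1}$, and hence on all of it. So the maps $F_r$ define a continuous equivariant map $F:U\to U'$ that preserves both foliations. The inverse isomorphism of skeletons provides its inverse.

By Lemma \ref{l:cover}, $\oo-U$ is closed and discrete. It is $G$-invariant, so it is empty or infinite. The end compactification of $U$ is the sphere $\oo\cup\{\infty\}$, and $\infty$ is either the only end or the only non-isolated end. The same holds for $U'$. Therefore $F$ extends to a homeomorphism $\oo\to\oo'$, which is equivariant and preserves the foliations. We conclude by Theorem \ref{t:barbot}. \qed

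\section{Bounding the blow ups}\label{sec:bounds}

\begin{lemma}\label{l:valence}
A vertex of valence two in a tree $\cT_w$ is a true corner of both chains through it. In particular there is no blow up along an edge of $T$ with two free ends.
\end{lemma}

\begin{proof}
Let $L_1$ and $L_2$ be the two lozenges at such a vertex $\theta$. They lie in the same two chains $\cC_e$ and $\cC_f$. Suppose that $\theta$ is not a true corner of $\cC_e$. By (R3), we may assume up to symmetry that $L_1$ and $L_2$ are exits for $e$, adjacent along a stable side. By Proposition \ref{p:doors} they are both entrances for $f$, so by (R3) they are also adjacent along an unstable side. Then $\theta$ has only two quadrants, a contradiction.

The last statement follows because every vertex in the tree of a thin wall has valence two.
\end{proof}

\begin{proposition}\label{p:bound}
There is an integer $N_0$, depending only on $M$, such that for every pseudo-Anosov flow on $M$ we have $k_v\le N_0$ at all free vertices, and there are at most $N_0$ doors modulo $G$.
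\end{proposition}

The proof occupies the rest of this section. Passing to a finite cover does not change $T'$ or the doors. It does not decrease the integers $k_v$ or the number of orbits of doors. So for this proposition, and only here, we may replace $M$ by a finite cover chosen independently of the flow.

We may thus assume that every piece is a product $F_v\times S^1$ with $F_v$ an orientable surface \cite[Lemma 2.1]{KL}. We may also assume that $G$ preserves the bipartition of $T$. Then the quotient graph $T/G$ has no loops, and there are no Klein bottles. We use the same letters for vertices and edges of $T$ and of $T/G$.

\subsection{The Euler number of a free piece}

Orient $M$ and fix the generators $h_v$. Orient each $F_v$ so that the product orientation is that of $M$. For an edge $e$ at $v$, let $c_{v,e}\in G_e$ be the oriented boundary curve of $F_v$. Let $\langle\ ,\ \rangle_v$ be the alternating form on $G_e$ with $\langle c_{v,e},h_v\rangle_v=1$. The forms coming from the two ends of $e$ are opposite.

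Let $v$ be free. An element $g\in G_e$ sends a gap $I$ belonging to $e$ to $\tau^{t}I$ for some integer $t$. This defines a homomorphism $t_{v,e}:G_e\to\Z$, with $t_{v,e}(h_v)=k_v$. The element $g$ shifts the sequence of true corners of the chain by $2t_{v,e}(g)$.

The Fuchsian image of $c_{v,e}$ moves the points of its gap in $\R\mathbb P^1$ in a definite direction. Put $\epsilon_v=1$ if this is the positive direction, and $\epsilon_v=-1$ otherwise. This sign compares the orientation of $F_v$ with that of the hyperbolic plane, so it does not depend on $e$. The formula for the relative Euler number of a Fuchsian representation \cite{Go} reads
\begin{equation}\label{eq:euler}
\sum_{e\text{ at }v}t_{v,e}(c_{v,e})=\kappa\,\epsilon_v\,|\chi(F_v)|,
\end{equation}
where the sum is over the boundary components of $F_v$. The sign $\kappa=\pm1$ depends only on orientation conventions.

\begin{lemma}\label{l:sign}
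If $v$ and $v'$ are adjacent free vertices, then $\epsilon_v=\epsilon_{v'}$.
\end{lemma}

\begin{proof}
Let $e$ be the edge joining them. Choose a lozenge $L$ of the corresponding chain that is an exit of $v$, and hence an entrance of $v'$. Let $\gamma\in G_e$ be a non-trivial element fixing the corners of the chain.

Suppose that $g\in G_e$ shifts the chain non-trivially. Then one corner of $L$ lies ahead of the other for this shift. Put $d(g)=1$ if $\gamma$ moves the points of $I^s(L)$ toward the end given by the corner that lies ahead, and $d(g)=-1$ otherwise. This definition does not refer to $v$ or $v'$. The shift and the map $g\mapsto\langle\gamma,g\rangle_v$ are homomorphisms with the same kernel. So the product $d(g)\,\mathrm{sign}\langle\gamma,g\rangle_v$ is independent of $g$.

We compute it with $g=h_v$, which shifts the chain in the positive direction of $A^s_v$. The image of $\gamma$ in $\Gamma_v$ is $c_{v,e}^{\,n}$, where $n=\langle\gamma,h_v\rangle_v\ne0$. By Lemma \ref{l:valence}, $I^s(L)$ is an entire gap, with no blow up. So $\gamma$ moves its points in the direction $\epsilon_v\,\mathrm{sign}(n)$. Hence
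\[
d(g)\,\mathrm{sign}\langle\gamma,g\rangle_v=\epsilon_v .
\]
At $v'$, the interval $I^s(L)$ has the form $]b,\tau a[$. It lies between two consecutive gaps preserved by $\gamma$, and there $\gamma$ moves points in the direction opposite to its direction in the gaps. The same computation therefore gives
\[
d(g)\,\mathrm{sign}\langle\gamma,g\rangle_{v'}=-\epsilon_{v'} .
\]
Since the two forms are opposite, $\epsilon_v=\epsilon_{v'}$.
\end{proof}

\subsection{Bounding the degrees}

For an edge $e$ from $v$ to $v'$, write additively
\[
h_{v'}=a_{v,e}\,h_v+b_e\,c_{v,e}.
\]
The integer $b_e=\langle h_{v'},h_v\rangle_v=\langle h_v,h_{v'}\rangle_{v'}$ is non-zero, and it is the same for the two ends of $e$.

Let $v$ be free. If $v'$ is free, then $t_{v,e}$ and $t_{v',e}$ measure the shift of the same chain. So $t_{v,e}=\eta_e\,t_{v',e}$ for a sign $\eta_e$, and $t_{v,e}(h_{v'})=\eta_ek_{v'}$. If $v'$ is periodic, then $h_{v'}$ fixes the chain and $t_{v,e}(h_{v'})=0$. In that case we put $k_{v'}=0$ and $\eta_e=1$. Equation \eqref{eq:euler} becomes
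\begin{equation}\label{eq:system}
\sum_{e=[v,v']}\frac{\eta_e\,k_{v'}-a_{v,e}\,k_v}{b_e}=\kappa\,\epsilon_v\,|\chi(F_v)| .
\end{equation}

Let $V$ be a connected component of the subgraph of $T/G$ spanned by the free vertices. By Lemma \ref{l:sign}, the vector $k=(k_v)_{v\in V}$ satisfies
\[
Ak=\sigma m .
\]
Here $A$ is a symmetric matrix, $\sigma=\pm1$, and $m=(|\chi(F_v)|)_{v\in V}$ has positive entries.

Suppose that a vector $n$ has non-negative entries and that $An=0$. Then
\[
\sigma\,(n\cdot m)=n\cdot Ak=An\cdot k=0,
\]
so $n=0$. Thus the polyhedron $\{x\ge0:\ Ax=\sigma m\}$ contains no ray, and it is compact. It depends only on $M$, on $V$, and on the signs $\eta_e$ and $\sigma$. There are finitely many such choices. So the degrees are bounded in terms of $M$.

\subsection{Bounding the number of doors}

For a wall $w$, the quotient $\cT_w/G_w$ is a finite graph with no vertex of valence one. Its Euler characteristic $\chi_w$ is $\chi(F_w)$ if $w$ is periodic, by Lemma \ref{l:wall}. It is $0$ if $w$ is thin. If this graph has $n_2$ vertices of valence two, then it has at most $n_2+3|\chi_w|$ edges.

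By Lemma \ref{l:valence}, every vertex of valence two is a true corner. A chain at a free vertex $v$ has at most $2k_v$ true corners modulo $G_e$. Let $q_v$ be the number of boundary components of $F_v$. Then the number of doors modulo $G$ is at most
\[
3\sum_{w\text{ periodic}}|\chi(F_w)|+2\sum_{v\text{ free}}q_vk_v .
\]
This proves Proposition \ref{p:bound}. \qed

\section{Proof of the Main theorem}\label{sec:conclusion}

We return to the original manifold $M$. Each door lies in two chains at its wall. So by Proposition \ref{p:bound}, each $\cC_e$ has at most $2N_0$ lozenges modulo $G_e$. Together with Lemma \ref{l:valence}, this proves part (1) with $N=2N_0$. Part (2) is Theorem \ref{t:rigid}. Part (3) follows from part (2) and the next result.

\begin{theorem}\label{t:finite}
The pseudo-Anosov flows on $M$ have finitely many skeletons up to isomorphism.
\end{theorem}

There are finitely many ways to declare the pieces free or periodic. We fix one of them, and this fixes $T'$.

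Let $s_e:G_e\to\Z$ be the shift on $\cC_e$, defined up to sign. For each $e$, it belongs to a finite set that is independent of the flow. Indeed, if the wall $w$ of $e$ is periodic, then $s_e(h_w)=0$ and the image of $s_e$ has index at most $2N_0$. If the wall is thin and lies between $v$ and $v'$, then $s_e(h_v)=\pm2k_v$ and $s_e(h_{v'})=\pm2k_{v'}$.

The homomorphisms $t_{v,e}$ at a free vertex are defined in $M$ as in Section \ref{sec:bounds}. They also belong to a finite set, because their values on the two fibers are bounded by $N_0$.

\subsection{Counting the local models}

Let $z$ be a vertex of $T'$, and consider the local models $\cM_z$ and $\cM'_z$ of two flows. We call them \emph{equivalent} if there are an automorphism $\beta$ of $G_z$, elements $g_e\in G_z$ indexed by the edges at $z$, and a $\beta$-equivariant isomorphism $f:\cM_z\to\cM'_z$, such that
\[
\beta(g)=g_e\,g\,g_e^{-1}\quad\text{for all }g\in G_e,
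\qquad\text{and}\qquad f(\cC_e)=g_e\,\cC'_e .
\]
If $z$ is a vertex of $T$, the second condition follows from the first, since $G_e$ determines the edge $e$ at $z$.

\begin{lemma}\label{l:local}
At each vertex $z$ there are finitely many local models up to equivalence.
\end{lemma}

\begin{proof}
{\bf Case 1: a thin wall.} The model is a line, on which $G_e$ acts through $s_e$. The index of $G_e$ in $G_z$ is at most two. An element outside $G_e$ acts either by a translation, which is determined by its square, or by a reflection. There are two reflections up to conjugation by translations. So there are finitely many models, even with $\beta=\mathrm{id}$.

\smallskip\noindent
{\bf Case 2: a scalloped room.} No element exchanges the two edges at $z$, because one chain has stable adjacencies and the other has unstable adjacencies. So $G_z=G_e$. The model is determined by the choice of the edge carrying the exits, the two shifts, and two parities. The parities record at which end of each line $\{j\}\times\R$ or $\R\times\{j\}$ the corner lies; these ends alternate with $j$. There are finitely many possibilities.

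\smallskip\noindent
{\bf Case 3: a free vertex $v$.} By Theorem \ref{t:free}, the model is determined by the action of $\rho$ on $\mu$ and by the number of cutting leaves in each gap of $A^s$ and $A^u$. These numbers are at most $2N_0$ and are constant on orbits of gaps. For a given $\rho$ there are finitely many orbits of gaps. So it is enough to count the representations $\rho$.

Fix a convex cocompact uniformization of the base. Every other one is conjugate, on its limit set and preserving the cyclic order, to this one or to its mirror image. We may therefore restrict attention to representations that lift one fixed uniformization and have given values of $k=k_v$ and of all the $t_{v,e}$.

Two such representations satisfy $\rho'(g)=\tau^{u(g)}\rho(g)$, where $u:G_v\to\Z$ obeys
\[
u(gg')=u(g)+o(g)\,u(g').
\]
Here $o(g)=\pm1$ is defined by $gh_vg^{-1}=h_v^{o(g)}$. Moreover $u$ vanishes on every $G_e$, and in particular on $h_v$. The functions $u$ with these properties form a finitely generated abelian group $B$.

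For $u\in B$, the map $\beta_u(g)=h_v^{u(g)}g$ is an automorphism of $G_v$ that is the identity on every $G_e$. It satisfies $\rho\circ\beta_u=\tau^{ku}\rho$. So there are at most $|B/kB|$ representations up to these automorphisms.

\smallskip\noindent
{\bf Case 4: a periodic vertex $w$.} By Lemma \ref{l:wall}, the model is a tree with a proper action of $\Gamma_w$. There are at most $N_0$ orbits of edges, and the orders of the stabilizers are bounded in terms of $\Gamma_w$. By Bass--Serre theory, the pair $(\Gamma_w,\cT_w)$ has finitely many isomorphism types.

Let $c_1,\dots,c_q\in\Gamma_w$ be generators of the boundary subgroups. Their translation lengths are at most $2N_0$. A proper cocompact action has only finitely many conjugacy classes of bounded translation length. So the data $(\Gamma_w,\cT_w,[c_1],\dots,[c_q])$ also have finitely many isomorphism types. In other words, there are finitely many models up to the group $\mathcal A$ of automorphisms of $\Gamma_w$ that preserve each conjugacy class $[c_j]$.

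It remains to see that a finite index subgroup of $\mathcal A$ is induced by automorphisms of $G_w$ that are conjugations on the groups $G_e$. By the Dehn--Nielsen--Baer theorem for orbifolds \cite{ZVC}, every element of $\mathcal A$ is induced by a homeomorphism of the base preserving each oriented boundary curve. For a finite index subgroup, the homeomorphism also fixes each cone point and its local orientation. We can then take it to be the identity near the boundary and near the cone points.

Away from the cone points, the piece is the circle bundle associated with the orientation cover of the base, because $M$ is orientable and the base has boundary. The homeomorphism lifts naturally to this bundle. The lift is the identity near the boundary and near the exceptional fibers. It thus gives a homeomorphism of the piece fixing the boundary pointwise, and this induces the required automorphism.
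\end{proof}

\subsection{Counting the gluings}

Choose one representative in each $G$-orbit of vertices of $T'$. For each orbit of edges, choose a representative $e$ at a chosen room $r$, and a representative $\bar e$ at a chosen wall $w$. Choose $t_e\in G$ with $t_e\bar e=e$. These choices describe $G$ as the fundamental group of a graph of groups.

A skeleton is determined by the models at the chosen vertices and by the isomorphisms
\[
j_e:\ \cC_{\bar e}\subset\cM_w\ \longrightarrow\ \cC_e\subset\cM_r
\]
induced by the elements $t_e$. Each $j_e$ is equivariant for the conjugation $G_{\bar e}\to G_e$ by $t_e$. The rest of the skeleton is obtained by translating these data over the tree.

Let $(\Phi_i)$ be an infinite sequence of flows. We must find two of them with isomorphic skeletons. By Lemma \ref{l:local}, after passing to a subsequence there are fixed models $\cM_z$ and equivalences
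\[
(\beta_{z,i},\ g_{e,i},\ f_{z,i}):\ \cM_z\longrightarrow\cM_z(\Phi_i).
\]
The map $g_{e,i}^{-1}f_{r,i}$ is a $G_e$-equivariant isomorphism from $\cC_e$ to $\cC_e(\Phi_i)$, and similarly at $\bar e$. So
\[
J_{e,i}=\big(g_{e,i}^{-1}f_{r,i}\big)^{-1}\circ j_e(\Phi_i)\circ\big(g_{\bar e,i}^{-1}f_{w,i}\big)
\]
is an equivariant isomorphism between two lines that do not depend on $i$.

Two such isomorphisms differ by an automorphism of $\cC_e$ that commutes with $G_e$, hence by a translation. There are only finitely many translations modulo those induced by $G_e$. Since $G_e$ is abelian, we are free to replace $g_{e,i}$ by $g_{e,i}\,g$ for any $g\in G_e$. This replaces $J_{e,i}$ by $g\,J_{e,i}$. After these replacements and a further extraction, $J_{e,i}=J_e$ is independent of $i$, for every chosen edge $e$.

Now the automorphisms $\beta_{z,i}$, the identity maps of the edge groups, and the elements $g_{e,i}$ and $g_{\bar e,i}$ define an automorphism of the graph of groups \cite{Bass}. On the path group it is $\beta_{z,i}$ on $G_z$, and it sends the edge letter $t_e$ to $g_{e,i}\,t_e\,g_{\bar e,i}^{-1}$. It induces an automorphism of $G$ and an equivariant automorphism of $T'$.

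The definition of $J_e$ can be rewritten as
\[
f_{r,i}\circ J_e=g_{e,i}\circ j_e(\Phi_i)\circ g_{\bar e,i}^{-1}\circ f_{w,i}.
\]
This says exactly that the translates of the maps $f_{z,i}$ agree along the edges. They therefore form an isomorphism from the skeleton built from $(\cM_z,J_e)$ onto the skeleton of $\Phi_i$. So all the flows in the subsequence have isomorphic skeletons. This proves Theorem \ref{t:finite} and the Main theorem. \qed

\section{Examples}

We illustrate the constraints imposed by \eqref{eq:system}. They are necessary conditions, and we make no claim that every solution is realized. Let $F_1$ and $F_2$ be orientable hyperbolic surfaces, each with one boundary component, and put $m_i=|\chi(F_i)|$. Glue $F_1\times S^1$ to $F_2\times S^1$ by
\[
c_2=-c_1,\qquad h_2=h_1+b\,c_1,\qquad b\neq0 .
\]

\head{Two free pieces}

The system is
\[
\eta k_2-k_1=\kappa\epsilon_1b\,m_1,\qquad \eta k_1-k_2=\kappa\epsilon_2b\,m_2 .
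\]
If $m_1=m_2$, $\eta=1$ and $\epsilon_1=-\epsilon_2$, it has infinitely many positive integer solutions. So the Euler numbers alone do not bound the degrees. Lemma \ref{l:sign} excludes this choice of signs. With $\epsilon_1=\epsilon_2$, adding the two equations rules out $\eta=1$. Hence both pieces can be free only if $m_1=m_2$, and then $k_1+k_2=|b|\,m_1$.

\head{A free piece and a periodic piece}

If the first piece is free and the second is periodic, then \eqref{eq:system} gives $k_1=|b|\,m_1$. The degree is determined by the manifold. More generally, \eqref{eq:system} determines the degree of any free product piece all of whose neighbors are periodic.

\begin{thebibliography}{BFrM}

\bibitem[Ba95a]{Ba95a} T. Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Ba95b]{Ba95b} T. Barbot, \emph{Mise en position optimale de tores par rapport \`a un flot d'Anosov}, Comment. Math. Helv. 70 (1995).

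\bibitem[Ba96]{Ba96} T. Barbot, \emph{Flots d'Anosov sur les vari\'et\'es graph\'ees au sens de Waldhausen}, Ann. Inst. Fourier 46 (1996).

\bibitem[BF13]{BF13} T. Barbot and S. Fenley, \emph{Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. 17 (2013).

\bibitem[BF15]{BF15} T. Barbot and S. Fenley, \emph{Classification and rigidity of totally periodic pseudo-Anosov flows in graph manifolds}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[BF21]{BF21} T. Barbot and S. Fenley, \emph{Free Seifert pieces of pseudo-Anosov flows}, Geom. Topol. 25 (2021). Section numbers refer to arXiv:1512.06341.

\bibitem[BF22]{BFcov} T. Barbot and S. Fenley, \emph{Orbital equivalence classes of finite coverings of geodesic flows}, preprint, 2022.

\bibitem[BBM]{BBM} T. Barthelm\'e, C. Bonatti and K. Mann, \emph{Non-transitive pseudo-Anosov flows}, arXiv:2411.03586.

\bibitem[BFrM]{BFrM} T. Barthelm\'e, S. Frankel and K. Mann, \emph{Orbit equivalences of pseudo-Anosov flows on 3-manifolds}, Invent. Math. (2025), arXiv:2211.10505.

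\bibitem[BM]{BM} T. Barthelm\'e and K. Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem[BP]{BP} T. Barthelm\'e and N. Paulet, \emph{Uniqueness of gluings and virtual finiteness of pseudo-Anosov flows on graph manifolds}, arXiv:2608.13526.

\bibitem[Bas]{Bass} H. Bass, \emph{Covering theory for graphs of groups}, J. Pure Appl. Algebra 89 (1993).

\bibitem[BY]{BY} F. B\'eguin and B. Yu, \emph{A uniqueness theorem for transitive Anosov flows obtained by gluing hyperbolic plugs}, Algebr. Geom. Topol. 23 (2023).

\bibitem[BC]{BC} J. Bowden and V. Colin, \emph{On the finiteness of Anosov flows on 3-manifolds via contact geometry}, arXiv:2609.03700.

\bibitem[BS]{BS} S. Buyalo and P. Svetlov, \emph{Topological and geometric properties of graph-manifolds}, St. Petersburg Math. J. 16 (2005).

\bibitem[Fe98]{Fe98} S. Fenley, \emph{The structure of branching in Anosov flows of 3-manifolds}, Comment. Math. Helv. 73 (1998).

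\bibitem[Fe99]{Fe99} S. Fenley, \emph{Foliations with good geometry}, J. Amer. Math. Soc. 12 (1999).

\bibitem[FM]{FM} S. Fenley and L. Mosher, \emph{Quasigeodesic flows in hyperbolic 3-manifolds}, Topology 40 (2001).

\bibitem[GL]{GL} D. Gabai and L. Q. Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems 4 (1984).

\bibitem[Go]{Go} W. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).

\bibitem[KL]{KL} M. Kapovich and B. Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. 8 (1998).

\bibitem[Pl]{Pl} J. Plante, \emph{Anosov flows, transversely affine foliations, and a conjecture of Verjovsky}, J. London Math. Soc. 23 (1981).

\bibitem[ZVC]{ZVC} H. Zieschang, E. Vogt and H.-D. Coldewey, \emph{Surfaces and planar discontinuous groups}, Lecture Notes in Math. 835, Springer, 1980.

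\end{thebibliography}

\end{document}
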